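\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\new}{\mathrm{new}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\osc}{osc}

\title[Extended states for Anderson--Bernoulli operators]
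{Extended states for Anderson--Bernoulli operators in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Anderson model on $\ZZ^d$, $d\ge3$, with any bounded
nonconstant iid potential has absolutely continuous spectrum at every
sufficiently small fixed coupling. The absolutely continuous part
carries a fraction of the density of states that tends to one as the
coupling tends to zero. For Bernoulli potentials, localized and
extended states therefore coexist. For laws with a bounded density,
the spectrum is purely absolutely continuous on any prescribed compact
subset of the open band that avoids its center. The proof replaces
unrevealed potentials by absorbers and reveals them one at a time.
Transmission between absorbers defines an electrical network that
stays transient. Rare bad regions receive substitute potentials,
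which are corrected later by perturbations of small rank.
\end{abstract}

\maketitle

\section{Introduction}

The Anderson--Bernoulli model describes an electron in a binary alloy.
In dimensions three and higher it is expected to have two phases at
weak disorder: localized states with Poisson eigenvalue statistics near
the spectral edges, and extended states in the bulk. This picture
should not depend on any regularity of the single-site law.

Much of the localized side has now been established. Localization holds
in one dimension \cite{CKM}, where Han recently proved Poisson
statistics at every nonzero coupling \cite{Han}. It also holds near the
bottom of the spectrum in all higher dimensions \cite{DS,LZ,LLZ}. The
existence of extended states is the first of Simon's problems
\cite{Simon}. A recent preprint \cite{OAI} obtains them for uniformly
distributed potentials. Here we prove that they exist for every bounded
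law, and in particular for the Bernoulli model.

\subsection{Model and main result}
Let $(V_x)_{x\in\ZZ^d}$ be iid with a compactly supported law $\mu$ of
mean zero and variance one. Every bounded nonconstant law has this form
after an affine change. Set
\[
 H=\Delta+\lambda V,\qquad (\Delta\psi)_x=\sum_{y\sim x}\psi_y,
\]
and write
\[
 g(z)=(H-z)^{-1}_{00},\qquad m(z)=(\Delta-z)^{-1}_{00}.
\]
For $d\ge3$ the function $m$ is continuous up to the real axis, and
$\im m>0$ on $(-2d,2d)$. The essential support of the absolutely
continuous spectrum of $H$ is the set of $E$ for which
$0<\im(H-E-i0)^{-1}_{xx}<\infty$ at some site $x$.

\begin{theorem}[Extended states]\label{thm:main}
Let $d\ge3$ and let $I\subset(-2d,2d)\setminus\{0\}$ be compact. There
are $c,\lambda_0>0$ such that, for each $0<\lambda<\lambda_0$, there is a
deterministic Borel set $I_\lambda\subset I$ with
$|I\setminus I_\lambda|\le\exp(-\lambda^{-c})$ and the following properties.
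\begin{enumerate}
\item For almost every $E\in I_\lambda$,
\begin{equation}\label{eq:main}
 \PP\bigl(|g(E+i0)-m(E)|>\lambda^c\bigr)\le\lambda^c .
\end{equation}
Almost surely, almost every $E\in I_\lambda$ belongs to the essential
support of the absolutely continuous spectrum of $H$.
\item If $\mu$ is H\"older continuous, one can take $I_\lambda=I$. If
$\mu$ has a bounded density, the spectrum in $I$ is almost surely purely
absolutely continuous.
\end{enumerate}
\end{theorem}

\begin{corollary}[Coexistence of the two phases]
For $d\ge3$ one has $\EE\norm{P_{\mathrm{ac}}(H)\delta_0}^2\to1$ as
$\lambda\to0$. If the $V_x$ are uniform signs and $\lambda>0$ is small,
then almost surely $H$ has both an interval of Anderson localization
and nonempty absolutely continuous spectrum.
\end{corollary}

The first assertion follows by integrating $\pi^{-1}\im g$ over
$I_\lambda$ and letting $I$ exhaust the band. The localized interval is
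supplied by \cite{LZ,LLZ}. For atomic laws we do not remove the
exceptional energies, and we do not exclude embedded singular spectrum.

\subsection{Proof strategy}
Fix a real energy $E$. We start with the absorbing potential
$-\lambda^2m(E)$ at every site and call all sites of a large cube
\emph{open}. To \emph{close} a site is to replace its absorber by
$\lambda V_x$. If the absorbers are suitably tuned, the resolvent $G$ is
nearly a martingale under closing. We must show that its diagonal
entries hardly move while the whole cube is closed.

Their fluctuations are governed by the network with conductances
$c_{xy}\asymp\lambda^2|G_{xy}|^2$ between absorbing sites. Closing a
site acts on this network, on average, as the star--mesh transformation
(Lemma~\ref{lem:close}). That transformation preserves effective
resistances. The initial network is transient because $d\ge3$, and
transience makes the fluctuations of the network small relative to its
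own Dirichlet form (Lemma~\ref{lem:form}). We can therefore thin the
open set repeatedly, with errors that decrease at each step
(Proposition~\ref{prop:thin}).

At fixed $\lambda$, these estimates fail on a small positive density of
blocks. In such a block we substitute a successful sample for the true
potential and record a \emph{defect}. Much later, an isolated defect has
small rank compared with the number of absorbers to which it is coupled.
A deterministic argument then restores its true values, unless $H$ has
an extremely accurate local quasimode at $E$
(Proposition~\ref{prop:restore}). Such quasimodes are rare for most $E$
by Fubini's theorem. This is the only source of exceptional energies.

\subsection{Comparison with earlier delocalization results}
The theorem of \cite{OAI} gives purely absolutely continuous spectrum on
an open energy interval for the uniform law, at small fixed coupling in
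$d\ge3$. Theorem~\ref{thm:main}(2) gives this conclusion for every
compactly supported bounded density and every $I$ as above.
Theorem~\ref{thm:main}(1) requires no regularity of the law. We compare
only the statements, and use no result of \cite{OAI}.

Earlier, absolutely continuous spectrum was known on trees
\cite{Klein,ASW} and for decaying random potentials \cite{Bourgain}.
Quantum diffusion on $\ZZ^d$ was proved up to times $\lambda^{-2-c}$ in
\cite{ESY,BDH}. Estimates on such time scales do not determine the
spectral type.

\subsection{Other related work}
Like Han's one-dimensional proof \cite{Han}, ours handles atomic laws by
revealing one potential at a time and controlling a conditional drift.
The tuning of the absorbers is a site-dependent form of the coherent
potential approximation \cite{Soven}. Exchanging absorption for
randomness is the principle of the characteristic flows in \cite{vSW,YY}.
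Matrix concentration was applied to the Anderson model in \cite{BDH}.
Our treatment of the network is modeled on the analysis of randomized
Gaussian elimination by Kyng and Sachdeva \cite{KS}. The bookkeeping of
defects follows the pattern of multiscale analysis \cite{FS}. The
deduction of purity uses the arguments of \cite{SW,JL}.

\section{Absorbing states and their networks}

This section defines the objects to be iterated and checks the initial
conditions. Fix $E\in I$, write $m=m(E)$, and let $Q$ be the centered
cube of side $3^N$. Constants depend only on $d,\mu,I$, and $\lambda$ is
small in terms of these. Lattice distances are taken in the maximum
norm. For vectors, $|\cdot|$ is the $\ell^2$ norm and $|\cdot|_1$ is the
$\ell^1$ norm. Submatrices are denoted by $G_{XY}$.

\subsection{Closing a site}
\begin{definition}[States]
A \emph{state} consists of an open set $A\subset Q$, values
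$v_x\in\operatorname{supp}\mu$ on $Q\setminus A$, and numbers $s_x$ with
$a_x=\im s_x>0$ on $\cO=A\cup Q^c$. We require $s_x=m$ on $Q^c$, and that
\[
 G=\bigl(\Delta-E+\lambda v1_{Q\setminus A}-\lambda^2s1_{\cO}\bigr)^{-1}
\]
exist as a bounded operator on $\ell^2(\ZZ^d)$.
\end{definition}

The matrix $G$ is symmetric and satisfies the Ward identity
$\im G=\lambda^2G^*a1_\cO G$. Let $G^\circ$ be $G$ with its diagonal set
to zero. For $x,y\in\cO$ define
\begin{equation}\label{eq:network}
 c_{xy}=\lambda^2a_xa_y|G^\circ_{xy}|^2,\qquad
 D_x=\sum_{y\in\cO}c_{xy}=a_x\bigl(\im G_{xx}-\lambda^2a_x|G_{xx}|^2\bigr).
\end{equation}
Functions $f$ on the network are real and vanish on $Q^c$. Its Dirichlet
form and our reference form are
\[
 \cE(f)=\frac12\sum_{x,y\in\cO}c_{xy}(f_x-f_y)^2,\qquad
 \cN(f)=\inf_{F:\ZZ^d\to\mathbb R}
 \Bigl\{\sum_{x\in\cO}(f_x-F_x)^2+\lambda^{-3}|\nabla F|^2\Bigr\}.
\]
The matrix of $\cE$ on $A$ is $D-c$. Write $\cG$ for its inverse, and
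$\cG(q)=\langle q,\cG q\rangle$. When vertices are removed, $\Tr\cE$
denotes the minimum of $\cE$ over the values at those vertices. The
inverse of $\Tr\cE$ is the restriction of $\cG$, and $\Tr\cN$ is the
reference form of the smaller set.

A state is \emph{admissible} if
\begin{equation}\label{eq:adm}
 |s_x-m|+|G_{xx}-m|\le c_*\quad(x\in A),\qquad \cE\ge c_*\cN .
\end{equation}
The constant $0<c_*<\frac14\min_I\im m$ is fixed in
Lemma~\ref{lem:initial}. If \eqref{eq:adm} holds up to a factor two,
then $a_x\asymp1$, and the Ward identity gives
\begin{equation}\label{eq:ward}
 \lambda^2\norm{G_{\cO X}}^2\lesssim\norm{G_{XX}},\qquad
 \lambda^2\norm{G_{\cO\cO}}\lesssim1,\qquad
 \lambda|G_{x\cO}|\asymp D_x\asymp1\quad(x\in A).
\end{equation}

Closing $z\in A$ adds $w=\lambda V_z+\lambda^2s_z$ at $z$. The new
resolvent is
\begin{equation}\label{eq:update}
 G^+=G-t\,G_{\cdot z}G_{z\cdot},\qquad
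 t=\frac{w}{1+wG_{zz}},\qquad |t|\lesssim\lambda .
\end{equation}
Averaging over $V_z\sim\mu$ defines the \emph{residual}
$r_z=\lambda^{-2}\EE t$. It is a holomorphic function of
$(s_z,G_{zz})$ of the form
\begin{equation}\label{eq:residual}
 r_z=s_z-G_{zz}+O(\lambda),
\end{equation}
uniformly on bounded sets.

\begin{lemma}[Star--mesh identity]\label{lem:close}
For distinct $x,y\in\cO\setminus\{z\}$,
\[
 c^+_{xy}=c_{xy}+(1+\omega)\frac{c_{xz}c_{zy}}{D_z}
 -2\lambda^2a_xa_y\re\bigl(t\,\overline{G_{xy}}G_{xz}G_{zy}\bigr),
\]
where $\omega$ does not depend on $x,y$, and $|\omega|\lesssim1$,
$|\EE\omega|\lesssim|r_z|$.
\end{lemma}

\begin{proof}
Take imaginary parts in $w=t/(1-tG_{zz})$ and use \eqref{eq:network}.
The result is $|t|^2D_z=\lambda^2a_z^2(1+\omega)$, with
$\omega=-\im t/(\lambda^2a_z)-2\re(tG_{zz})$. Now expand $|G^+_{xy}|^2$.
\end{proof}

The numbers $c_{xy}+c_{xz}c_{zy}/D_z$ are exactly the conductances of
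$\Tr\cE$ after $z$ is removed.

\subsection{Good states and locality}
Set $\alpha=10^{-4}/d$ and $b=1/(10d)$. A large exponent $p=p(d)$ is
chosen in Section~\ref{sec:iteration}. We use parameters
\begin{equation}\label{eq:parameters}
 \kappa\le\lambda^{1/(d+2)},\qquad \Lambda=\kappa^{-\alpha},\qquad
 1\le R\le\kappa^{-2p},\qquad \kappa^{-1}\le\Gamma\le e^\Lambda .
\end{equation}
Put $R'=\lambda^{-2}\Lambda^4R$, and let $\ell$ be the least power of
three above $\lambda^{-2}\kappa^{-5}R$. We write $X\prec Y$ for
$|X|\le C|\log\kappa|^CY$.

\begin{definition}[Good and local states]
Let $L_{xy}=\lambda^2(G^\circ_{xy})^2$ for $x,y\in A$. A state is
\emph{$\kappa$-good} if the following hold.
\begin{enumerate}[label=(G\arabic*)]
\item $A$ is $\lambda\kappa^{-4}$-separated, and $|r_x|\le\kappa$ on $A$.
\item $\lambda^2\sum_{y\in A}|G^\circ_{xy}|^4\le\kappa^2$ for $x\in A$.
\item $\norm L\le\Lambda^{-1/2}$.
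\item $\cG(q)\le(1+\Lambda^{-1/2})\langle q,D^{-1}q\rangle
       +\lambda^2\kappa^3|q|_1^2$ for all $q\ge0$ on $A$.
\end{enumerate}
It is \emph{$(R,\Gamma)$-local} if
$\norm G_R:=\sup_\varphi\norm{e^\varphi Ge^{-\varphi}}\le\Gamma$, where
$\varphi$ ranges over bounded real $R^{-1}$-Lipschitz functions.
\end{definition}

These properties weaken as $\kappa,R,\Gamma$ increase. Locality implies
$|G_{xy}|\le\Gamma e^{-|x-y|/R}$.

A passage to a state with $A_\new\subset A$ has \emph{error $e$} if
$s_x$ and $G_{xx}$ change by at most $e$ on $A_\new$, and
$\cE_\new\ge(1-e)\Tr\cE$. In that case $r_x$ and $D_x$ change by $O(e)$,
and $\cG_\new\le(1-e)^{-1}\cG$ on $A_\new$. If the change $\delta G$ also
satisfies
\begin{equation}\label{eq:rows}
 \max_{y\in A_\new}|\delta G_{xy}|+\lambda|\delta G_{xA_\new}|\le e
 \qquad(x\in A_\new),
\end{equation}
then $\norm L$ and the fourth root of the sum in (G2), both taken on
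$A_\new$, change by $O(e)$. This follows from the Schur test and the
triangle inequality in $\ell^4$.

\begin{lemma}[Propagation of locality]\label{lem:local}
Change the potential of an admissible $(R,\Gamma)$-local state by a
diagonal $w=O(\lambda)$ supported on $A$. If the new resolvent satisfies
$\lambda^2\norm{G^\new_{AA}}\lesssim\Lambda^2$, then
$\norm{G^\new}_{R'}\le\Gamma^3$.
\end{lemma}

\begin{proof}
Let $\varphi$ be $R^{-1}$-Lipschitz. The entire function
$\zeta\mapsto e^{\zeta\varphi}G_{AA}e^{-\zeta\varphi}$ is
$O(\lambda^{-2})$ on the imaginary axis, and is bounded by $e^\Lambda$
for $|\re\zeta|\le1$. By the three-lines theorem it is
$O(\lambda^{-2})$ for $|\re\zeta|\le1/\Lambda$. By Cauchy's estimate, its
value at $\zeta=R/R'$ differs from $G_{AA}$ by $O(\Lambda^{-3})$.

The inverse $(1+wG_{AA})^{-1}=1-wG^\new_{AA}$ has norm
$O(\Lambda^2/\lambda)$. A Neumann series gives the same bound after
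conjugation. Insert it in
$G^\new=G-G_{\cdot A}(1+wG_{AA})^{-1}wG_{A\cdot}$.
\end{proof}

For such resolvents, entries at distance at least $\ell/10$ are bounded
by $\exp(-1/\kappa-|x-y|/2R')$. We call a term \emph{negligible} if it is
$O(e^{-c/\kappa})$ and decays exponentially on a length $\kappa^{-C}$.
Such terms can be summed over the lattice uniformly in $Q$, and they
absorb factors $e^{C\Lambda}$. Negligible conductances contribute at most
$\kappa\cN(f)$ to a Dirichlet form, because
\[
 (f_x-f_y)^2\lesssim(f_x-F_x)^2+(f_y-F_y)^2
 +|x-y|\sum_{\text{path}}|\nabla F|^2
\]
along a shortest lattice path from $x$ to $y$.

\subsection{Transience}
A \emph{block} $B$ of side $3^j$ is a translate of the centered cube of
that side by an element of $3^j\ZZ^d$. Let $B^*$ be the concentric cube
three times as large. Given a set $U$ with
$B^*\setminus Q\subset U\subset B^*\cap\cO$, define $\cN_B$ like $\cN$,
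using only the sites of $U$ and the lattice edges in $B^*$.

\begin{lemma}[Decomposition of finite-energy functions]\label{lem:sobolev}
Let $A$ be $\lambda\kappa^{-4}$-separated and let $B$ have side at least
$\ell$. Every $f$ on $U$ is a sum $f'+f''$ of functions vanishing on
$Q^c$ with
\[
 |f'|^2\lesssim\cN_B(f),\qquad
 (\osc f'')^2\lesssim\lambda^2\kappa^4\cN_B(f).
\]
If the state is admissible, then
\begin{equation}\label{eq:transience}
 \cG(q)\lesssim|q|^2+\lambda^2\kappa^4|q|_1^2 .
\end{equation}
\end{lemma}

\begin{proof}
Take a minimizing $F$. By Poincar\'e's inequality, its averages over
nested cubes of sides $u$ and $3u$ differ by at most $Cu^{1-d/2}$ times
the norm of $\nabla F$ on the larger cube. Since $d\ge3$, these bounds
are summable over $u=3^j$.

Let $u$ be the largest power of three not exceeding
$\max(1,\lambda\kappa^{-4})$. For $x\in U\cap A$, let $f''_x$ be the
average of $F$ on the block of side $u$ containing $x$. These blocks are
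disjoint, so summing the scales below $u$ bounds $|f'|^2$. Summing the
larger scales gives $|f''_x-\bar F|^2\lesssim\lambda^3u^{-1}\cN_B(f)$,
where $\bar F$ is the average over $B^*$.

If $B^*$ meets $Q^c$, it contains a block congruent to $B$ on which
$f=0$. The squared average of $F$ there is at most $\ell^{-d}\cN_B(f)$.
Hence $\bar F^2\lesssim\lambda^2\kappa^4\cN_B(f)$, which accounts for the
zero values of $f''$. Taking $B\supset Q$ and using $\cE\ge c_*\cN$ gives
\eqref{eq:transience} by duality.
\end{proof}

\subsection{The initial state}
\begin{lemma}[Uniform absorption]\label{lem:initial}
The state $A=Q$, $s\equiv m$ is $\lambda^{1/(d+2)}$-good and
$(C\lambda^{-2},C\lambda^{-2})$-local. It satisfies
$|G_{xx}-m|\lesssim\lambda$, and $\cE\ge2c_*\cN$ for a suitable $c_*$.
\end{lemma}

\begin{proof}
Put $z=E+\lambda^2m$ and $\eta=\im z\asymp\lambda^2$. Locality is the
Combes--Thomas estimate. In terms of Bessel functions,
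\[
 G_{0x}=i\int_0^\infty e^{izt}\prod_{j=1}^d(-i)^{x_j}J_{x_j}(2t)\,dt .
\]
We use the standard bounds $|J_n|\le1$,
$|J_n(u)|\lesssim|u^2-n^2|^{-1/4}$ and $|J_n(u)|\le(u/2)^{|n|}/|n|!$.
They give $|m(z)-m|\lesssim\lambda$, and hence (G1).

The integral over $t\le|x|/4$ is exponentially small. H\"older's
inequality for three of the factors bounds the remaining integral by
$C|x|^{-1/2}$. Splitting the sum in (G2) at radius $u$ and using
\eqref{eq:ward} bounds it by $C(\lambda^2u^d+u^{-1})$. The choice
$u=\lambda^{-2/(d+1)}$ proves (G2).

Let $\hat c$ and $\hat L$ be the Fourier transforms of
$\lambda^2a^2|G_{0x}|^2$ and $\lambda^2G_{0x}^2$. The terms $x=0$
contribute only $O(\lambda^2)$. Write $\boldsymbol\pi=(\pi,\dots,\pi)$.
Graf's formula
$\sum_nJ_n(2t)J_n(2u)e^{in\theta}=J_0(2|te^{i\theta}-u|)$ and the identity
$|te^{i\theta}-u|^2=(t-u)^2+4tu\sin^2(\theta/2)$ give, for
$k\in[-\pi,\pi]^d$,
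\begin{equation}\label{eq:symbols}
 |\hat c(k)|+|\hat L(k+\boldsymbol\pi)|
 \lesssim\lambda^2\int_0^\infty\!\!\int_0^\infty
 \frac{e^{-\eta(t+u)}\,dt\,du}{(1+|t-u|)^{5/4}(\sqrt{tu}\,|k|)^{1/4}}
 \lesssim\Bigl(\frac{\lambda^2}{|k|}\Bigr)^{1/4}.
\end{equation}
This is $O(\lambda^{1/8})$ for $|k|\ge\lambda^{3/2}$.

For smaller $k$, let $\varepsilon(\xi)=2\sum_j\cos\xi_j$. The two
denominators $\varepsilon(\xi)-z$ and $\varepsilon(\xi+k+\boldsymbol\pi)-z$
in the convolution formula for $\hat L(k+\boldsymbol\pi)$ have sum
$-2E+o(1)$. Since $E\ne0$, partial fractions give
$|\hat L(k+\boldsymbol\pi)|\lesssim\lambda^2\int|\varepsilon(\xi)-z|^{-1}d\xi
\lesssim\lambda$. This proves (G3).

The symbol of $\cE$ is $\sigma(k)=\hat c(0)-\hat c(k)$. It equals
$D+O(\lambda^{1/8})$ for $|k|\ge\lambda^{3/2}$. Positivity of the
conductances gives $\sigma(nk)\le n^2\sigma(k)$, so
$\sigma(k)\gtrsim\min(1,\lambda^{-3}|k|^2)$. Thus $\cE\gtrsim\cN$.
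Finally,
\[
 \cG(q)\le\int\frac{|\hat q(k)|^2}{\sigma(k)}\frac{dk}{(2\pi)^d}
 \le(1+C\lambda^{1/8})D^{-1}|q|^2+C\lambda^{9/2}|q|_1^2,
\]
which proves (G4).
\end{proof}

\section{Thinning the open set}

We now close all but a fraction of about $1/\Lambda$ of the open sites.
The resulting state is better than the one we started with.

\begin{proposition}[Thinning]\label{prop:thin}
Start from an admissible, $\kappa$-good, $(R,\Gamma)$-local state whose
open potentials have not been inspected. Put $\kappa'=\kappa\Lambda^{-b}$.
There is a random procedure with error $\kappa^{1/4}$ that produces a
$\kappa'$-good, $(R',\Gamma^3)$-local state. It never closes the origin,
and it inspects $V$ only at sites that it closes.

The procedure treats the blocks of side $\ell$ successively.
Conditionally on the past, each block \emph{fails} with probability at
most $\exp(-\log^2\kappa)$. Outside failed blocks, $v_x=V_x$ at all
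newly closed sites.
\end{proposition}

A superscript $0$ will refer to the starting state.

\subsection{Choosing the survivors}
\begin{lemma}[Survivors]\label{lem:select}
There is a $\lambda\kappa'^{-4}$-separated set $A'\subset A^0$, containing
the origin if $A^0$ does, such that with $\cO'=A'\cup Q^c$,
\begin{gather}
 \sum_{y\in A'}c^0_{xy}\lesssim\Lambda^{-1}\lesssim\sum_{y\in\cO'}c^0_{xy}
 \qquad(x\in A^0),\label{eq:mass}\\
 \lambda^2\sum_{y\in A'\setminus\{x\}}|G^0_{xy}|^4
 \lesssim\kappa^2\Lambda^{-1/3}\qquad(x\in A').\label{eq:light}
\end{gather}
\end{lemma}

\begin{proof}
Say that distinct $x,y\in A^0$ conflict if $|x-y|<\lambda\kappa'^{-4}$ or
$\lambda^2|G^0_{xy}|^4>\kappa^2\Lambda^{-1/2}$. By (G1) and (G2), each
site has $O(\Lambda^{1/2})$ conflicts. Mark sites independently with
probability $1/\Lambda$, and keep the marked sites having no marked
conflict. Each site is kept with probability comparable to $1/\Lambda$.

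Since $\sum_{y\in A^0}(c^0_{xy})^2\lesssim\kappa^2$, the squared
influences of the marks on $\sum_{y\in A'}c^0_{xy}$ sum to
$O(\Lambda\kappa^2)$. By the bounded-differences inequality, this sum is
within $\kappa^{1/2}$ of its mean except with probability $e^{-\Lambda}$.
This gives \eqref{eq:mass} at $x$. The sum of $\lambda^2|G^0_{xy}|^4$ over
marked $y\ne x$ not in conflict with $x$ has mean at most
$\kappa^2/\Lambda$. By Chernoff's bound it exceeds
$\kappa^2\Lambda^{-1/3}$ with probability at most $e^{-\Lambda^{1/6}}$.

After discarding negligible terms, the events at $x$ depend only on
marks within distance $2\ell$. Each event therefore depends on at most
$\kappa^{-C}$ others, and the Lov\'asz local lemma gives a marking that
works for all $x$. If $0\in A^0$, add it and delete its conflicts. This
changes \eqref{eq:mass} by $O(\Lambda\kappa)$ and adds at most
$\kappa^2\Lambda^{-1/2}$ to \eqref{eq:light}.
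\end{proof}

\subsection{Closing a block}
We must close $T=A^0\setminus A'$. Give the blocks of side $\ell$ one of
$3^d$ colors, so that the cubes $B^*$ of one color are disjoint. Treat
the blocks one at a time, color by color. Within $B$, let $Z$ be the part
of $T\cap B$ that is still open. At each step, close a uniformly chosen
$z\in Z$.

For open $x$, define
\[
 \Phi_x=\lambda^2\sum_{y\in A\setminus\{x\}}|G_{xy}-G^0_{xy}|^4,\qquad
 h_x=\lambda^2|G_{xT}|^2-C_0\Lambda\lambda^2|G_{x\cO'}|^2 .
\]
The first term of $h_x$ includes the closed sites of $T$. By
\eqref{eq:mass} we can fix $C_0$ so that $h_x\le-1$ initially. We maintain
the following conditions.
\begin{enumerate}[label=(\alph*)]
\item $|G_{xy}-G^0_{xy}|\le\kappa^{9/10}$ and $\Phi_x\le\kappa^2$ for
open $x,y$.
\item $\norm L\le2\Lambda^{-1/2}$.
\item $h_x\le0$ for open $x\in T$, and $\lambda^2\norm{G_{TT}}\le\Lambda^2$.
\item $\cE\ge(1-\kappa^{1/3})\Tr\cE^0$, and the local comparison
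\eqref{eq:localboot} below holds.
\end{enumerate}

While these hold, $|r_x|\lesssim\kappa^{9/10}$, and (G2) holds up to a
constant. By (c) and \eqref{eq:ward}, Lemma~\ref{lem:local} applies, so
the state is $(R',\Gamma^3)$-local. Also, for open $z\in T$,
\begin{equation}\label{eq:escape}
 \lambda^2|G_{zT}|^2\lesssim\Lambda,\qquad
 \sum_{y\in\cO'}c_{zy}\gtrsim\Lambda^{-1}.
\end{equation}
Our basic variance bound is, for $x\in A$ and $F\in\ell^2(\cO)$,
\begin{equation}\label{eq:basic}
 \lambda^4\sum_{z\in A}|G^\circ_{xz}|^2|(G^\circ F)_z|^2
 \lesssim\lambda^3\kappa\,\max_{z\in A}|(G^\circ F)_z|\;|(G^\circ F)_A|
 \lesssim\kappa|F|^2 .
\end{equation}
It follows from Cauchy--Schwarz, (G2) and \eqref{eq:ward}.

By (a) and (d), condition (G4) persists up to constant factors in its
two error terms. All terms of the series
$\cG=\sum_{n\ge0}(D^{-1}c)^nD^{-1}$ have nonnegative entries. Keeping
$n=0,2$ gives
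\begin{equation}\label{eq:spread}
 |c_{AA}\,q|^2\lesssim\Lambda^{-1/2}|q|^2+\lambda^2\kappa^3|q|_1^2
 \qquad(q\ge0).
\end{equation}

Suppose that closing $z$ adds $\Xi_z$ to a scalar, or to a matrix of
dimension at most $\kappa^{-C}$. Below, $\EE$ averages over $V_z$. Call
$\norm{\sum_{z\in Z}\EE\Xi_z}$ the \emph{drift}. Say that the
\emph{noise} is at most a deterministic number $\nu$ if, at every step,
\[
 \norm{\Xi_z}\le\nu,\qquad
 \Bigl\|\sum_{z\in Z}\EE\,\Xi_z\Xi_z^*\Bigr\|\le\nu^2,\qquad
 \Bigl\|\sum_{z\in Z}\EE\,\Xi_z^*\Xi_z\Bigr\|\le\nu^2 .
\]
For positive semidefinite increments, a common bound on $\norm{\Xi_z}$
and the drift also bounds the noise.

\begin{lemma}[Accumulation over a block]\label{lem:freedman}
Except with probability $\exp(-2\log^2\kappa)$, all partial sums over
the block of the increments minus their conditional means are
$\prec\nu$. If the drift is at most $\nu'$, the sums of conditional means
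are $\prec\nu'$.
\end{lemma}

\begin{proof}
The matrix Freedman inequality \cite{Tropp} concerns an $n\times n$
martingale with increments bounded by $K$ and both predictable quadratic
variations bounded by $\sigma^2$. It says that the norm ever exceeds $u$
with probability at most $2n\exp(-u^2/(2\sigma^2+2Ku/3))$.

The uniform choice of $z$ supplies a factor $1/|Z|$ at each step, and
these factors sum to $O(\log\ell)$. Take $K=2\nu$,
$\sigma^2=C\nu^2\log\ell$ and $u=\nu|\log\kappa|^3$.
\end{proof}

We apply this lemma to the increments listed in the next two proofs,
stopped at the first violation of (a)--(d). Only scalars indexed by
sites of $B^*$, and compressions of matrices to $B^*$, are needed. All
other changes are negligible. Matrices indexed by open sites are padded
with zeros.

The block \emph{succeeds} if all these $\kappa^{-C}$ martingale bounds
hold. If the run with the true potentials fails, we discard it and rerun
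the block with independent samples until one succeeds. Thus every
retained run is successful. Each site lies in only $3^d$ cubes $B^*$, so
the scalar and operator norm bounds remain valid after summing over all
blocks.

The next two lemmas hold up to and including the first violation of
(a)--(d). They improve each condition, so no violation occurs.

\subsection{Resolvent estimates}
\begin{lemma}[Resolvent estimates]\label{lem:resolvent}
On the current open set,
\[
 \norm{L-L^0}\prec\Lambda^{-1},\qquad
 G_{xy}-G^0_{xy}\prec\kappa,\qquad
 \Phi_x\prec\kappa^2\Lambda^{-1/4}.
\]
Moreover, $h_x\le-\frac12$ for open $x\in T$, and
$\lambda^2\norm{G_{TT}}\prec\Lambda^{3/2}$.
\end{lemma}

\begin{proof}
\emph{1. The matrix $L$.} Off the diagonal, its increment is
\[
 -2\lambda^2t\,G^\circ_{xz}G^\circ_{xy}G^\circ_{zy}
 +\lambda^{-2}t^2L_{xz}L_{zy}.
\]
Apply the first term to a vector $f$. By \eqref{eq:basic}, the sum over
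$z$ of its squared norm is at most
$C\kappa\lambda^2\sum_{x,y}|G_{xy}f_y|^2\lesssim\kappa|f|^2$. This term is
a symmetric matrix, so its noise is $O(\kappa^{1/2})$. Its summed mean has
entries $-2\lambda^4G^\circ_{xy}(G^\circ r1_ZG^\circ)_{xy}$. By
Cauchy--Schwarz and \eqref{eq:ward}, their absolute row sums are
$O(\kappa^{9/10})$.

The second term has drift $O(\norm L^2)=O(\Lambda^{-1})$. Its noise is
$O(\kappa)$, because $|L_{\cdot z}|\lesssim\kappa$. Deleting its diagonal
costs at most a factor two in the norm of the accumulated sum. This
proves the first bound.

\emph{2. Entries.} We first record a consequence of (b). Consider
matrices $L\beta$, with $L$ taken at any preceding time and $\beta$
diagonal and bounded by a constant. Each has $\ell^\infty$ operator norm
$O(1)$. A product of $k$ such matrices has $\ell^2$ norm
$O(\Lambda^{-k/2})$ and range $O(\ell)$, up to negligible terms. Since
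$\ell\le\kappa^{-C}$, there is a constant $k_0$ with
\begin{equation}\label{eq:products}
 \norm{L_1\beta_1\cdots L_{k_0}\beta_{k_0}}_{\infty\to\infty}\le\kappa .
\end{equation}

The increment $-tG^\circ_{xz}G^\circ_{zy}$ has noise $O(\kappa)$ by (G2),
and drift $O(\max|r_z|)$. For $x=y$ its summed mean is $-(L1_Zr)_x$. Let
$u_x=G_{xx}-G^0_{xx}$, so that $r_x=r^0_x+O(|u_x|)$. On the sites open at
time $j$ we obtain
\[
 u(j)=e(j)+\sum_{i<j}|Z_i|^{-1}L_i\beta_i\,u(i),\qquad
 \max_x|e_x(j)|\prec\kappa,
\]
with $\beta_i$ bounded and supported on $Z_i$. Substitute this identity
into itself $k_0$ times. Up to negligible terms, only boundedly many
blocks contribute at a given site, so each time sum has total weight
$O(\log\ell)$. The terms containing $e$ are $\prec\kappa$. The remaining
term is $\prec\kappa$ by \eqref{eq:products}. Hence $u_x,r_x\prec\kappa$,
and the off-diagonal bound follows from the drift estimate.

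\emph{3. The fourth moment.} Put $u_y=G_{xy}-G^0_{xy}$ and
$F_y=|u_y|^2\bar u_y$ on $A\setminus\{x\}$. By (a),
$\lambda|F|\le\kappa^{19/10}$. Removing the term $y=z$ can only decrease
$\Phi_x$, so its increment is at most
\[
 -4\lambda^2\re\bigl(tG^\circ_{xz}(G^\circ F)_z\bigr)
 +C\lambda^4\sum_y|u_y|^2|G^\circ_{xz}G^\circ_{zy}|^2
 +C\lambda^6\sum_y|G^\circ_{xz}G^\circ_{zy}|^4 .
\]
By \eqref{eq:basic} and \eqref{eq:ward}, the first term has noise and
drift $O(\kappa^{1/2}\lambda|F|)=O(\kappa^{12/5})$. The other two terms are
nonnegative. The third sums over $z$ to $O(\kappa^4)$. For the second,
apply \eqref{eq:spread} to $q=c_{Ax}$, which has $|q|\lesssim\lambda\kappa$
and $|q|_1\lesssim1$. Its sum over $z$ is at most
\[
 C\sum_y|u_y|^2(c_{AA}q)_y\lesssim\frac\kappa\lambda|c_{AA}q|
 \lesssim\kappa^2\Lambda^{-1/4}.
\]

\emph{4. The function $h$.} Write $h_x=\lambda^2\sum_y\chi_y|G_{xy}|^2$,
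with $\chi=1_T-C_0\Lambda1_{\cO'}$, and put $F_y=\chi_y\overline{G_{xy}}$.
For $z\ne x$, its increment is
\[
 -2\lambda^2\re\bigl(tG_{xz}(GF)_z\bigr)+|t|^2|G_{xz}|^2h_z .
\]
The second term is nonpositive. By (c) and \eqref{eq:escape},
\[
 \lambda|F|\lesssim\Lambda,\qquad
 \lambda^2\max_{z\in Z}|(GF)_z|\lesssim\Lambda^2,\qquad
 \lambda^3|(GF)_Z|\lesssim\Lambda^3 .
\]
The calculation in \eqref{eq:basic} bounds the noise of the first term by
$C\Lambda^3\kappa^{1/2}$. Cauchy--Schwarz gives the same bound for its
drift. Hence $h_x\le-\frac12$.

\emph{5. The norm on $T$.} The increment of $\lambda^2G_{TT}$ is
$-\lambda^2tG_{Tz}G_{zT}$. By \eqref{eq:ward} and (c),
$\lambda^4\norm{G_{TZ}}^2\lesssim\Lambda^2$. The drift is therefore
$O(\kappa^{9/10}\Lambda^2)$. By \eqref{eq:escape}, the noise is
$O(\Lambda^{3/2})$.
\end{proof}

\subsection{The Dirichlet form}
An absolute error in the conductance matrix could destroy transience.
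We need an error that is small relative to the Dirichlet form.

For the current block, let $U$ consist of the absorbing sites of $B^*$
other than those of $T\cap B$. Define $\cN_B$ using this set. After $j$
steps in the block, let $\cE^B_j$ be the part of $\cE$ with both
endpoints in $B^*$, and put $\cH_j=\cE^B_j+\cN_B$. If $B^*\subset Q$, we
work modulo constants. The comparison required in (d) is
\begin{equation}\label{eq:localboot}
 \tfrac12\Tr\cH_0\le\cH_j\le2\Tr\cH_0 .
\end{equation}

\begin{lemma}[Relative error of the network]\label{lem:form}
One has $|\cH_j-\Tr\cH_0|\lesssim\kappa^{2/5}\Tr\cH_0$ on every function,
and $\cE\ge(1-C\kappa^{2/5})\Tr\cE^0$.
\end{lemma}

\begin{proof}
\emph{1. Decomposition.} Every $f$ on the current vertices of $B^*$ can
be written as $f'+f''$, with $f'$ supported on $A$ and
\begin{equation}\label{eq:decomp}
 |f'|^2\lesssim\Lambda\cH_j(f),\qquad
 (\osc f'')^2\lesssim\lambda^2\kappa^4\cH_j(f).
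\end{equation}
On $U$ this is Lemma~\ref{lem:sobolev}. For $z\in Z$, let $f''_z$ be the
average of $f''$ over $U$ with weights $c_{zy}$. By \eqref{eq:escape},
$|f'_z|^2\lesssim\Lambda\sum_{y\in U}c_{zy}((f_z-f_y)^2+|f'_y|^2)$.
Summing over $z$ proves \eqref{eq:decomp}.

\emph{2. One step.} All sums now run over current vertices of $B^*$.
Lemma~\ref{lem:close} gives $\cH_{j+1}=\Tr\cH_j+\Theta_z$, where
$\Theta_z=\omega M_z+N_z$ and
\begin{align*}
 M_z(f)&=\min_{u\in\mathbb R}\sum_xc_{xz}(f_x-u)^2,\\
 N_z(f)&=-\lambda^2\re\sum_{x,y}t\,a_xa_y\overline{G_{xy}}\,
          G^\circ_{xz}G^\circ_{zy}(f_x-f_y)^2 .
\end{align*}
The negligible change in $D_z$ caused by restriction to $B^*$ is included
in $\omega$. Let $\norm\cdot_*$ be the norm dual to $\cH_j$. We claim that
\begin{equation}\label{eq:relative}
 \sum_{z\in Z}\sup_{V_z}\norm{\Theta_z(f,\cdot)}_*^2
 \lesssim\Lambda\kappa\,\cH_j(f),\qquad
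 \Bigl|\sum_{z\in Z}\EE\Theta_z(f)\Bigr|\lesssim\kappa^{9/10}\cH_j(f).
\end{equation}

By (G2), $c_{xz}\lesssim\kappa$ for $x\in A$. Thus \eqref{eq:decomp} gives
$0\le M_z\lesssim\Lambda\kappa\cH_j$. Also $\sum_zM_z\le2\cE^B_j$.
Cauchy--Schwarz for the form $M_z$ and the bounds on $\omega$ prove
\eqref{eq:relative} for $\omega M_z$.

For $N_z$, put $F^y_x=\lambda a_x\overline{G_{xy}}(f_y-f_x)$, so that
$\sum_y|F^y|^2\lesssim\cE^B_j(f)$. By symmetry, for any test function
$\phi$ and any constant $u$,
\[
 |N_z(f,\phi)|\lesssim\lambda^2\sum_y|\phi_y-u|\,|G^\circ_{zy}|\,
 |(G^\circ F^y)_z| .
\]
Decompose $\phi$ by \eqref{eq:decomp}, and take $u$ to be a value of
$\phi''$. Cauchy--Schwarz and $\lambda|G_{z\cO}|\lesssim1$ give
\[
 \norm{N_z(f,\cdot)}_*^2\lesssim
 \Lambda\lambda^4\sum_{y\in A}|G^\circ_{zy}|^2|(G^\circ F^y)_z|^2
 +\kappa^4\lambda^4\sum_y|(G^\circ F^y)_z|^2 .
\]
Sum over $z$, using \eqref{eq:basic} for the first term and
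\eqref{eq:ward} for the second. This gives the first bound in
\eqref{eq:relative}.

For the second bound, compress all matrices to the current vertices of
$B^*$. Then $\lambda^2\norm{[f,G]}_\HS^2\asymp\cE^B_j(f)$. The Leibniz rule
for commutators gives
\[
 \Bigl|\sum_z\EE N_z(f)\Bigr|
 \lesssim\lambda^4\norm{[f,G]}_\HS\norm{[f,G^\circ r1_ZG^\circ]}_\HS
 \lesssim\max_z|r_z|\;\cE^B_j(f).
\]

\emph{3. Accumulation.} We pass to inverse forms, for which taking a
trace is restriction. Let $\mathcal V_j$ be the space of charges on the
current open sites of $B^*$, with total charge zero if $B^*\subset Q$.
These spaces decrease with $j$. Give $\mathcal V_0$ the inner product
$\cH_0^{-1}$. By \eqref{eq:localboot}, it is equivalent to $\cH_j^{-1}$ on
$\mathcal V_j$.

For $q\in\mathcal V_{j+1}$ and $f=\cH_j^{-1}q$, the resolvent expansion gives
\[
 \cH_{j+1}^{-1}(q)=\cH_j^{-1}(q)-\Theta_z(f)
 +O\bigl(\norm{\Theta_z(f,\cdot)}_*^2\bigr).
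\]
Both $\Theta_z(f)$ and $\norm{\Theta_z(f,\cdot)}_*^2$ are quadratic forms
in $q$ on all of $\mathcal V_j$. Extend them to $\mathcal V_0$ by
orthogonal projection onto $\mathcal V_j$, which is known before the step.
By \eqref{eq:relative}, both have noise and drift
$O((\Lambda\kappa)^{1/2})$. Apply Lemma~\ref{lem:freedman} and restrict
the sums to the current space of charges. This gives
$\cH_j^{-1}=(1+O(\kappa^{2/5}))\cH_0^{-1}$ on $\mathcal V_j$, which is the
first assertion.

\emph{4. Summing over blocks.} Let $\cE^-$ be the form at the start of
the current color. Extend a given $f$ to the sites closed in that color,
using the minimizing extension in each block. The cubes $B^*$ are
disjoint, and all remaining changes of conductances are negligible. The
extension $\tilde f$ therefore satisfies
\[
 \cE^-(\tilde f)\le(1+C\kappa^{2/5})\cE(f)+C\kappa^{2/5}\cN(\tilde f).
\]
Since $\cN\lesssim\cE^-$, the last term can be absorbed on the left.
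Iterating over at most $3^d$ colors proves the second assertion.
\end{proof}

\subsection{Retuning the absorbers}
\begin{proof}[Proof of Proposition~\ref{prop:thin}]
After $T$ has been closed, Lemmas~\ref{lem:select}
and~\ref{lem:resolvent} give, on $A'$,
\begin{equation}\label{eq:gain}
 \norm L\prec\Lambda^{-1},\qquad
 \lambda^2\sum_{y\in A'}|G^\circ_{xy}|^4\prec\kappa^2\Lambda^{-1/4},\qquad
 r_x\prec\kappa .
\end{equation}
For the first bound we used the Schur test and \eqref{eq:mass}, which
give $\norm{L^0_{A'A'}}\lesssim\Lambda^{-1}$.

The residual must still be reduced. By \eqref{eq:ward} and a Neumann
series, the map $(s_x)_{x\in A'}\mapsto(r_x)_{x\in A'}$ is bounded and
holomorphic on an $\ell^\infty$ ball of constant radius. Since
$\partial G_{xx}/\partial s_y=\lambda^2G_{xy}^2$, equation
\eqref{eq:residual} shows that its derivative is $\beta'(1-\beta L)$,
with diagonal $\beta,\beta'=1+O(\lambda)$. By \eqref{eq:products}, this
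derivative has a bounded inverse on $\ell^\infty$. One Newton step
$\delta s\prec\kappa$ therefore makes $r_x\prec\kappa^2$.

For this step, $\delta G=\lambda^2G\,\delta s\,G^\new$ satisfies
\eqref{eq:rows} with $e\prec\kappa$. On $\ell^2(\cO')$,
\[
 [f,G^\new]=(1-\lambda^2G\,\delta s)^{-1}[f,G](1-\lambda^2\delta s\,G)^{-1},
\]
so the relative change of $\cE$ is also $\prec\kappa$. The total error is
at most $\kappa^{1/4}$, and \eqref{eq:gain} gives (G1)--(G3) for $\kappa'$.

For (G4), use in the starting state the identity
\[
 \cG=D^{-1}+D^{-1}cD^{-1}+D^{-1}c\,\cG\,cD^{-1}.
\]
By \eqref{eq:mass} and the Schur test,
$\norm{c^0_{A'A'}}+\norm{c^0_{A^0A'}}^2\lesssim\Lambda^{-1}$. Applying
\eqref{eq:transience} to the last term gives, for $q$ on $A'$,
\[
 \cG^0(q)\le(1+C\Lambda^{-1})\langle q,(D^0)^{-1}q\rangle
 +C\lambda^2\kappa^4|q|_1^2 .
\]
The error bound transfers this to the new state and proves (G4) for
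$\kappa'$. Finally, $\lambda^2\norm{G^\new_{A^0A^0}}\lesssim\Lambda^2$ by
(c) and \eqref{eq:ward}, so Lemma~\ref{lem:local} gives locality.
\end{proof}

\section{Restoring the true potential}

This section shows that a small isolated set of substituted values can
be corrected. The argument is deterministic.

Let $\cD\subset Q\setminus A$ contain every site where $v_x\ne V_x$. Its
\emph{clusters} are the components obtained by joining points at
distance at most $\ell$.

\begin{proposition}[Restoration]\label{prop:restore}
Start from an admissible, $\kappa$-good, $(R,\Gamma)$-local state. Assume
$\Lambda\ge1/\lambda$ and $e^{-\Lambda}\le\gamma\le\Gamma^{-100}$. There
is a procedure with error $\kappa^{1/40}$ that produces a
$\kappa^{1/100}$-good, $(\Lambda^2\ell,\gamma^{-2})$-local state.

It closes some sites within distance $\ell$ of $\cD$, with their true
values, and inspects no other open site. It sets $v=V$ on each cluster
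$S$ with $|S|\le\Lambda$, unless some unit vector $\psi$ supported within
distance $\ell/2$ of $S$ satisfies
\begin{equation}\label{eq:quasimode}
 |(H-E)\psi|\le\gamma^{1/3}.
\end{equation}
\end{proposition}

\subsection{Spreading the coupling to a cluster}
A wave emitted from $S$ may be absorbed mostly at a few open sites.
Changing the potential on $S$ could spoil the estimates at those sites,
so we close them first. Let $G^Z$ be the resolvent after $Z\subset A$ has
been closed with its true values, and set
\[
 Y_Z=\im G^Z_{SS}+\gamma,\qquad
 U_Z=\lambda\,G^Z_{\cO\setminus Z,\,S}\,Y_Z^{-1/2}.
\]
The Ward identity gives $\norm{U_Z}\lesssim1$.

\begin{lemma}[Spreading]\label{lem:spreading}
If $|S|\le\Lambda$, one can successively reveal and close a set $Z$ of at
most $\kappa^{-1/9}$ sites, within distance $\ell/10$ of $S$, so that every
row of $U_Z$ indexed by $A\setminus Z$ has squared norm at most
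$\kappa^{1/11}$.
\end{lemma}

\begin{proof}
By (G2), off-diagonal entries of $G_{AA}$ are at most
$\theta=\kappa^{2/5}$. Let $Z\subset Z'$ have at most $\kappa^{-1/9}$
elements, and put $X=Z'\setminus Z$. Then
\begin{equation}\label{eq:few}
 G^{Z'}=G^Z-G^Z_{\cdot X}\cT G^Z_{X\cdot},\qquad
 \norm\cT\lesssim\lambda,\qquad
 \lambda\norm{G^Z_{\cO\setminus Z,\,X}}\lesssim1 .
\end{equation}
For $Z=\varnothing$ this follows from $\norm{G_{XX}}\lesssim1$ and
\eqref{eq:ward}. In that case the remaining entries on $A$ change by
$O(|X|\theta^2)=o(\theta)$, so the same argument covers general $Z$.
Lemma~\ref{lem:local} shows that every such $G^Z$ is
$(R',\Gamma^3)$-local. By \eqref{eq:few} and the Ward identity,
\begin{equation}\label{eq:monotone}
 Y_{Z'}\le C\,Y_Z .
\end{equation}

Put $\tau=\kappa^{1/10}$, $J=\lceil\Lambda^3\rceil$ and $Z_0=\varnothing$.
Obtain $Z_{j+1}$ from $Z_j$ by adding the open sites whose rows in
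$U_{Z_j}$ have squared norm above $\tau$. There are $O(\Lambda/\tau)$ of
these, and locality puts them within $\ell/10$ of $S$. Thus
$|Z_J|\le\kappa^{-1/9}$. Write $Y_j=Y_{Z_j}$. By \eqref{eq:few}, for
$x\in A\setminus Z_{j+1}$,
\begin{equation}\label{eq:lightrow}
 \lambda\bigl|G^{Z_{j+1}}_{xS}Y_j^{-1/2}\bigr|
 \le\tau^{1/2}+C\theta\kappa^{-1/18}\lesssim\tau^{1/2}.
\end{equation}

It remains to find a step at which $Y_{j+1}$ is not much smaller than
$Y_j$. Let $P_j=\sum_{i\le j}Y_i^{-1}$. If $Y_{j+1}^{-1}\le P_j$ fails,
then $\det P_{j+1}\ge2\det P_j$. Since $\gamma\le Y_j$ and
$Y_0\le2\Gamma$, we have $\log(\det P_J/\det P_0)\lesssim\Lambda^2$. The
inequality therefore holds for some $j<J$. For the first such $j$,
\eqref{eq:monotone} gives $Y_{j+1}^{-1}\le P_j\le CJ\,Y_j^{-1}$. By
\eqref{eq:lightrow}, the rows of $U_{Z_{j+1}}$ at open sites have squared
norm $O(J\tau)\le\kappa^{1/11}$. We stop with $Z=Z_{j+1}$.
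\end{proof}

\subsection{Correcting the clusters}
\begin{proof}[Proof of Proposition~\ref{prop:restore}]
First consider each cluster with $|S|\le\Lambda$ separately, starting
from the given state. Close the set $Z$ of Lemma~\ref{lem:spreading}.
Then add $W=\lambda(V-v)1_S$ if the resulting operator has an inverse of
norm at most $\gamma^{-1}$. Otherwise leave $S$ unchanged. This test uses
only revealed values.

\emph{1. A rejected cluster gives a quasimode.}
Since $\norm{G^Z}\le\Gamma^3$, the resolvent identity shows that rejection
requires a unit vector $\xi$ on $S$ with
$|(1+WG^Z_{SS})\xi|\le\gamma^{3/4}$. Put $\psi=G^Z\xi$, so that
$1\lesssim|\psi|\le\Gamma^3$. The operator with $W$ added maps $\psi$ to
$(1+WG^Z_{SS})\xi$. Pairing with $\psi$ and taking imaginary parts gives
$\lambda^2|\psi_{\cO\setminus Z}|^2\lesssim\Gamma^3\gamma^{3/4}$.

Replacing all absorbers by their true potentials therefore changes the
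image of $\psi$ by $o(\gamma^{1/3})$. By locality, $\psi$ is negligible
beyond distance $\ell/2$ from $S$, and in particular on the other
clusters. Truncation and normalization give \eqref{eq:quasimode}.

\emph{2. The effect of one cluster.}
For an accepted cluster, put $Y=\im G^Z_{SS}$ and
$\cT=(1+WG^Z_{SS})^{-1}W$. The matrix $\cT$ is symmetric. It equals
$W-WG^\new_{SS}W$, so $\norm\cT\lesssim\gamma^{-1}$. Since $W$ is real,
$-\im\cT=\cT^*Y\cT$. It follows that
\[
 \norm{Y^{1/2}\cT Y^{1/2}}\le1,\qquad
 \norm{Y^{1/2}\cT}^2\le\norm\cT,\qquad
 \norm{Y_Z^{1/2}\cT Y_Z^{1/2}}\lesssim1 .
\]
Together with \eqref{eq:few}, this expresses $\lambda^2\delta G$ on
$\cO\setminus Z$ as a sum of at most two terms $UKU^{\mathsf T}$, with
$U=\lambda G_{\cO\setminus Z,\,Z}$ or $U=U_Z$. In both cases,
\begin{equation}\label{eq:lowrank}
 \norm K+\norm U\lesssim1,\qquad
 \norm U_\HS^2\lesssim\kappa^{-1/9},\qquad
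 \max_{x\in A\setminus Z}|U_{x\cdot}|^2\le\kappa^{1/11}.
\end{equation}
The rows of $U$ are negligible beyond distance $\ell/3$ from $S$.

\emph{3. All clusters together.}
Now make all these changes simultaneously, and let $w$ be the total
diagonal perturbation. Its support $X$ splits into pieces of diameter
$O(\Lambda\ell)$ at mutual distance at least $\ell/2$. Thus $1+wG_{XX}$ is
block diagonal up to a negligible term, and each block has an inverse of
norm $O(\gamma^{-1})$. A Neumann series in $\norm\cdot_{\Lambda^2\ell}$
shows that $\delta G$ is the sum of the single-cluster changes and a
negligible term. It also gives
$\norm{G^\new}_{\Lambda^2\ell}\lesssim\Gamma^2\gamma^{-1}$, which proves
locality. Since $\lambda^{-1}\le\Lambda$, the bounds \eqref{eq:lowrank} give
\eqref{eq:rows} with $e=\kappa^{1/30}$.

\emph{4. The Dirichlet form.}
Enclose the $\ell$-neighborhood of each treated cluster in a cube $B^*$
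of side comparable to $\Lambda\ell$. These cubes overlap at most
$C\Lambda^d$ times. Given $f$ on the new absorbing set, decompose it in
$B^*$ by Lemma~\ref{lem:sobolev}, and let $u$ be a value of $f''$. Up to
negligible conductances, \eqref{eq:lowrank} gives
\[
 \norm{[f,UKU^{\mathsf T}]}_\HS^2
 \lesssim\sum_{x\in B^*}(f_x-u)^2|U_{x\cdot}|^2
 \lesssim\kappa^{1/11}\cN_B(f).
\]
Extend $f$ to $\tilde f$ by giving it the value $u$ on $Z$. Since
$c_{xz}\lesssim\kappa$ on $A$, the old edges meeting $Z$ contribute
$O(|Z|\kappa\,\cN_B(f))$. Summing over clusters yields
\[
 \cE(\tilde f)^{1/2}\le\cE_\new(f)^{1/2}+\kappa^{1/30}\cN(\tilde f)^{1/2}.
\]
Admissibility absorbs the last term. The error is therefore at most
$\kappa^{1/40}$. Together with \eqref{eq:rows}, this gives (G1)--(G4) for
$\kappa^{1/100}$.
\end{proof}

\section{Iteration and the absolutely continuous spectrum}\label{sec:iteration}

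We alternate thinning and restoration until the potential in $Q$ is the
true one. We then let $Q$ grow.

\subsection{The sequence of scales}
Set
\[
 p_1=\frac{2d+5}{\alpha b},\qquad p=1000p_1,\qquad
 p_2=\frac{(d+2)p}{\alpha},
\]
and define
\[
 \kappa_0=\lambda^{1/(d+2)},\qquad \kappa_{i+1}=\kappa_i^{p_2},\qquad
 \rho_i=\kappa_i^{-p},\qquad \gamma_i=e^{-1/\kappa_i}.
\]
Round $i$ starts with an admissible, $\kappa_i$-good,
$(\rho_i,\exp\kappa_i^{-\alpha})$-local state and a defect set $\cD_i$.
Lemma~\ref{lem:initial} supplies the first state, with
$\cD_0=\varnothing$.

In round $i$, apply Proposition~\ref{prop:thin} until
$\kappa\le\kappa_{i+1}^{100}$. Add the sites closed in failed blocks to the
defect set. Then apply Proposition~\ref{prop:restore} with
$\gamma=\gamma_i$. The defects that are not restored form $\cD_{i+1}$.

We check the parameters. Each thinning replaces $\kappa$ by
$\kappa^{1+\alpha b}$. A round therefore has boundedly many steps, and
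$\kappa\ge\kappa_{i+1}^{200}$ throughout. Each step multiplies $R$ by at most
$(\kappa/\kappa')^{p_1}$. Hence
\begin{equation}\label{eq:lengths}
 R\le\rho_i\kappa^{-p_1}\le\kappa^{-2p},\qquad
 \Lambda^2\ell\le\rho_i\kappa^{-2p_1}\le\rho_{i+1}/10 .
\end{equation}
Each step triples $\log\Gamma$ and multiplies $\Lambda$ by more than three,
so \eqref{eq:parameters} persists. At restoration,
\[
 \Lambda\ge\kappa_{i+1}^{-\alpha}=\rho_i^{d+2},\qquad
 \log\Gamma\lesssim\kappa_i^{-\alpha}.
\]
These give the hypotheses of Proposition~\ref{prop:restore}. Since
$\gamma_i^{-2}\le\exp\kappa_{i+1}^{-\alpha}$, its output can start the next
round. The errors of all operations sum to $O(\kappa_0^{1/4})$, so
admissibility is never lost.

\subsection{Sparsity of the defects}
Let $H_i$ be the restriction of $H$ to the centered cube of radius
$\rho_{i+1}/3$. Define $I_\lambda$ as the set of $E\in I$ such that
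\begin{equation}\label{eq:regular}
 \PP\bigl(\operatorname{dist}(E,\operatorname{spec}H_i)\le\gamma_i^{1/3}\bigr)
 \le\gamma_i^{1/6}\qquad\text{for all }i\ge0 .
\end{equation}
The left side has integral $O(\rho_{i+1}^d\gamma_i^{1/3})$ in $E$. By
Markov's inequality,
\[
 |I\setminus I_\lambda|\le C\sum_i\rho_{i+1}^d\gamma_i^{1/6}
 \le\exp(-\lambda^{-c}).
\]

\begin{lemma}[Sparse defects]\label{lem:sparse}
Let $E\in I_\lambda$ and $q_i=\rho_{i+1}^{-2d}$. Then
$\PP(X\subset\cD_i)\le q_i^{|X|}$ for every finite $\rho_i$-separated set $X$.
\end{lemma}

\begin{proof}
We use induction on $i$. If $x\in\cD_{i+1}$, its cluster was either too
large or rejected. A large cluster has more than $\Lambda$ points within
distance $\Lambda\ell$ of $x$. By \eqref{eq:lengths}, the cube of radius
$\rho_{i+1}/3$ about $x$ therefore has one of three properties.
\begin{enumerate}[label=(\roman*)]
\item It meets a block that failed in round $i$.
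\item It contains more than $\rho_i^{d+2}$ points of $\cD_i$, and hence a
$\rho_i$-separated set of $\lceil\rho_i\rceil$ such points.
\item The restriction of $H$ to it has an eigenvalue within
$\gamma_i^{1/3}$ of $E$.
\end{enumerate}
Take $n$ points that are $\rho_{i+1}$-separated. The probability that a
specified property holds at all of them is at most $u^n$, where
respectively
\[
 u=C\rho_{i+1}^de^{-\log^2\kappa_i},\qquad
 u=(C\rho_{i+1}^dq_i)^{\rho_i},\qquad u=\gamma_i^{1/6}.
\]
The first bound uses the conditional failure probabilities of distinct
blocks. The second uses the induction hypothesis. The third uses
\eqref{eq:regular} and independence on disjoint cubes.

For small $\lambda$, each value of $u$ is at most $(q_{i+1}/3)^3$. If
$X\subset\cD_{i+1}$ is $\rho_{i+1}$-separated, one property holds at a third
of its points. Summing over the $3^{|X|}$ assignments of properties
completes the induction.
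\end{proof}

\subsection{Completion of the proof}
For $\im z>0$, put
\[
 g_Q(z)=\bigl(\Delta+\lambda V1_Q-z-\lambda^2m(z)1_{Q^c}\bigr)^{-1}_{00}.
\]
This is a Herglotz function. Its definition involves none of the
energy-dependent choices made above.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Finite cubes.} Fix $E\in I_\lambda$. The origin can be closed in
round $i$ only if a defect lies within distance $\rho_{i+1}$ of it. By
Lemma~\ref{lem:sparse}, the probability that this ever occurs is at most
\[
 C\sum_i\rho_{i+1}^d\bigl(q_i+e^{-\log^2\kappa_i}\bigr)\le\kappa_0/2 .
\]
Choose $i$ so large that $\lambda\kappa_i^{-4}>\operatorname{diam}Q$ and
$|Q|q_i\le\kappa_0/2$. With probability at least $1-\kappa_0$, round $i$
starts with $A=\{0\}$ and $\cD_i=\varnothing$. Summing the errors gives
$|G_{00}-m|\lesssim\kappa_0^{1/4}$.

Closing the origin changes $G_{00}$ by $O(\lambda)$. The resulting
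invertible operator is the one defining $g_Q$ at $z=E$. Hence, uniformly
in $Q$,
\begin{equation}\label{eq:finite}
 \PP\bigl(|g_Q(E+i0)-m(E)|\le C\kappa_0^{1/4}\bigr)\ge1-\kappa_0 .
\end{equation}

\emph{Infinite volume.} Let $\mathcal C(u)=(u-i)/(u+i)$. By strong
resolvent convergence, $\mathcal C(g_Q)\to\mathcal C(g)$ in the upper
half-plane for every realization. These analytic functions are bounded
by one, so their boundary values converge weak-$*$ in $L^\infty$. For
every Borel set $J\subset I_\lambda$, lower semicontinuity of the $L^1$
norm, Fatou's lemma and \eqref{eq:finite} give
\[
 \int_J\EE\bigl|\mathcal C(g(E+i0))-\mathcal C(m(E))\bigr|\,dE
 \lesssim\kappa_0^{1/4}|J| .
\]
The integrand is thus $O(\kappa_0^{1/4})$ almost everywhere on
$I_\lambda$. Markov's inequality proves \eqref{eq:main}.

For such $E$, consider the event that
$0<\im(H-E-i0)^{-1}_{yy}<\infty$ for some $y$. It is translation
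invariant and has positive probability, so it has probability one.
Fubini's theorem finishes the proof of (1).

\emph{Regular laws.} The Wegner estimate for general laws
\cite{CGK} bounds the expected number of eigenvalues in an interval of
length $\epsilon$ by a constant times the volume times
$\sup_u\PP(\lambda V_0\in[u,u+\epsilon])$. For H\"older continuous $\mu$
and small $\lambda$, this gives \eqref{eq:regular} at every energy.

Suppose finally that $\mu$ has a bounded density. Let $G$ now denote the
boundary values of the resolvent of $H$. Each $G_{0y}$ comes from a
function of bounded type. That function is not identically zero, because
its leading coefficient at infinity counts shortest paths. Hence
$G_{0y}$ is finite and nonzero at almost every energy.

At such an energy, suppose $\im G_{yy}>0$. Adding $u\in\mathbb R$ to the
potential at $y$ changes $G_{00}$ to $G_{00}-uG_{0y}^2/(1+uG_{yy})$. These
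values lie on a nondegenerate circle in the closed upper half-plane, so
at most one is real. Since $V_y$ has no atoms, (1) implies that almost
surely $\im g(E+i0)>0$ for almost every $E\in I$.

Write $g=(\lambda V_0-\Sigma)^{-1}$, where $\Sigma$ is a Herglotz function
independent of $V_0$. The singular part of the spectral measure of
$\delta_0$ in $I$ is carried by the set where $\Sigma$ has no finite
boundary value with positive imaginary part. This set is Lebesgue null
and does not depend on $V_0$. The integral of the spectral measure over
$\lambda V_0\in\mathbb R$ is Lebesgue measure \cite{SW}, so the singular
part vanishes almost surely. The same holds at every site, which proves (2).
\end{proof}

\appendix
\section{AI disclosure}
This paper was produced by an AI system. Its proofs have not been
formalized or independently refereed.

\end{document}
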